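\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\TT}{\mathbf T^2}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HN}{\mathcal H_N}
\newcommand{\TN}{T_N}
\newcommand{\UN}{U_N}
\newcommand{\OPN}{\operatorname{Op}_N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dz}[1]{\|#1\|_{\Z}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[A criterion for quantum unique ergodicity]
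{A criterion for quantum unique ergodicity for linear maps of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition on a sequence of integers
$N$ for all eigenfunctions of a quantized cat map $A$ to become uniformly
distributed along it. The condition involves only the residues modulo $N$
of one entry of the powers of $A$. Nothing is assumed about the order of
$A$ modulo $N$ or the factorization of $N$.

The main step is a structure theorem for unitary operators which commute
up to phases and all have a large mean in one state. From the criterion we
recover the density one theorem of Kurlberg and Rudnick, and construct
scars for which the order is as large as $\exp((\log N)^{2/5-o(1)})$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum ergodicity}
A hyperbolic matrix $A\in SL(2,\Z)$ acts chaotically on the torus $\TT$.
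If it satisfies a parity condition, recalled in Section~\ref{s:qm}, we
call it a {\em cat map}. The quantization of Hannay and Berry \cite{HB}
attaches to each integer $N\geq1$, the inverse Planck constant, a Hilbert
space $\HN$ of dimension $N$, an operator $\OPN(f)$ for every
$f\in C^\infty(\TT)$, and a unitary propagator $\UN(A)$. By the quantum
ergodicity theorem \cite{BDB,Ze}, most members of an eigenbasis of
$\UN(A)$ are close to uniformly distributed when $N$ is large. We are
concerned with {\em all} eigenfunctions. Say that {\em quantum unique
ergodicity} (QUE) holds along an infinite set $\CN$ of positive integers
if for every $f\in C^\infty(\TT)$,
$$
\max_\psi\Big|\ip{\OPN(f)\psi,\psi}-\int_{\TT}f\Big|\to0
\qquad\text{as } N\to\infty,\ N\in\CN,
$$
where $\psi$ runs over the normalized eigenfunctions of $\UN(A)$.

Kurlberg and Rudnick \cite{KR} proved that QUE holds along a set of density
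one. Their method needs the order $\ord(A,N)$ of $A$ modulo $N$ to exceed
$N^{1/2}$, and they raised the problem of treating smaller orders. Bourgain
\cite{Bo} showed that $\ord(A,N)>N^\eps$ suffices for prime $N$, and
obtained a power saving for almost all $N$. Ostafe, Shparlinski and Voloch
\cite{OSV} gave an explicit exponent. Higher dimensions are treated in
\cite{KORS}, and powers of a fixed prime in \cite{BS}. In the other
direction, Faure, Nonnenmacher and De Bi\`evre \cite{FND} found
eigenfunctions which are not equidistributed (``scars'') along a sequence
with $\ord(A,N)\ll\log N$. These results leave open the question of exactly
which sequences have QUE.

\subsection{Beyond density one}
We answer this question by an arithmetic criterion. Let $b_k$ be the upper
right entry of $A^k$. Modulo $N$ it has period $t=\ord(A,N)$. Write $\{x\}$
for the representative of $x$ modulo $1$ in $(-\frac12,\frac12]$, and
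$\|\cdot\|_1$ for the trace norm of a matrix, the sum of its singular
values. For an integer $h\geq1$ put
$$
\sigma_h(N)=\max\left\{\frac{|S|}{t}\ :\ S\subseteq\Z/t\Z,\quad
\Big\|\Big(\Big\{\frac{hb_{k-l}}N\Big\}\Big)_{k,l\in S}\Big\|_1\leq|S|
\right\}.
$$
For comparison, a matrix of the same size with random entries in
$(-\frac12,\frac12]$ has trace norm of order $|S|^{3/2}$.

\begin{thm}\label{main thm}
Let $A$ be a cat map and $\CN$ any infinite set of positive integers. Then
QUE holds along $\CN$ if and only if for every $h\geq1$,
$$
\sigma_h(N)\to0\qquad\text{as }N\to\infty,\ N\in\CN.
$$
\end{thm}

The first part of the following corollary is the theorem of \cite{KR}. Our
derivation of it uses no information on the size of $\ord(A,N)$.

\begin{cor}\label{main cor}
i) QUE holds along a set of density one.

ii) Whether QUE holds along $\CN$ depends on $A$ only through the real
quadratic field generated by its eigenvalues.
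\end{cor}

If $\ord(A,N)\ll\log N$, then taking for $S$ an interval of length
$c\log N$ shows that $\sigma_1(N)\gg1$, so QUE fails. The criterion also
detects scars at much larger orders.

\begin{thm}\label{scar thm}
For every cat map $A$ there are $c>0$ and a set $\mathcal B$ of integers,
having at least $\exp((\log x)^{2/5-o(1)})$ elements up to $x$, such that
for $N\in\mathcal B$,
$$
\ord(A,N)\geq\exp\big((\log N)^{2/5-o(1)}\big)
$$
and $|\ip{\OPN(\cos4\pi x_1)\psi,\psi}|\geq c$ for some normalized
eigenfunction $\psi$.
\end{thm}

\subsection{Outline of the argument}
The translation operators along an orbit of $A$ commute up to phases, which
are essentially the numbers $hb_{k-l}/N$. That such phases constrain
invariant states was exploited for the noncommutative torus, with a fixed
parameter, by Narnhofer and Thirring \cite{NT}; see also \cite{Ne}.

If $\sigma_h(N)$ is large, then on a dense set of times the same phases are
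realized by short translations in a Euclidean phase space of possibly high
dimension. A Gaussian state there can be converted into a scarred
eigenfunction. This is done in Section~\ref{s:easy}.

The main work is to show that there is no other source of scars
(Theorem~\ref{structure thm}). We choose a state and a dense set of times
which make the means of the operators nearly as large as possible. If the
means are not close to $1$ in modulus, we find a dense subset on which the
operators almost commute after a Gaussian correction, and then increase the
means by measuring a random sample of the operators. The measurements are
analyzed in Section~\ref{s:measure}, by an adaptation of the conditioning
arguments of Barak, Raghavendra and Steurer \cite{BRS} and of Brand\~ao and
Harrow \cite{BrH}. The subset is found in Section~\ref{s:structure}. In
Section~\ref{s:residues} we use hyperbolicity to pass to the least residues
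$\{hb_{k-l}/N\}$. Theorem~\ref{scar thm} is proved in
Section~\ref{s:scars}, using random products of cyclotomic polynomials.

Our argument gives no rate of convergence. We also do not know whether the
exponent $2/5$ is optimal, or whether the criterion holds along every
sequence of primes with $\ord(A,p)/\log p\to\infty$.

\subsection{Notation}
We write $e(z)=e^{2\pi iz}$ and $\dz{x}=|\{x\}|$, and use $\ll$ and
$O(\cdot)$ in the usual way. The symbol $\E_k$ denotes the average over a
finite index set, and $\E$ alone an expectation. Inner products are linear
in the first variable, projections are orthogonal, and
$\ip X_\psi=\ip{X\psi,\psi}$. A {\em skew} matrix is a real antisymmetric
one. The {\em factorization norm} $\gamma(M)$ of a matrix is the least value
of $\max_k\|x_k\|\cdot\max_l\|y_l\|$ over all representations
$M_{kl}=\ip{x_k,y_l}$ by vectors in a Hilbert space. Its basic properties
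are listed in the Appendix.

\section{Quantum mechanics on the torus}\label{s:qm}

\subsection{Observables}
We follow the conventions of \cite{KR}. On $\HN=L^2(\Z/N\Z)$ define, for
$n\in\Z^2$,
$$
\TN(n)\psi(Q)=e\Big(\frac{n_1n_2}{2N}\Big)e\Big(\frac{n_2Q}N\Big)
\psi(Q+n_1),
$$
and set $\OPN(f)=\sum_n\widehat f(n)\TN(n)$. Then $\TN(n)^*=\TN(-n)$ and
\begin{equation}\label{e:product}
\TN(m)\TN(n)=e\Big(\frac{\omega(m,n)}{2N}\Big)\TN(m+n),\qquad
\omega(m,n)=m_1n_2-m_2n_1.
\end{equation}
Up to sign, $\TN(n)$ depends only on $n$ modulo $N$, and the operators
belonging to distinct classes are linearly independent. If $m,n\in2\Z^2$
are congruent modulo $N$, then $m_1m_2\equiv n_1n_2\bmod 2N$, so that
$\TN(m)=\TN(n)$.

\subsection{Cat maps}
We assume that $|\tr A|>2$ and that the product of the entries in each row
of $A$ is even. The propagator then satisfies
\begin{equation}\label{e:egorov}
\UN(A)^*\TN(n)\UN(A)=\TN(nA).
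\end{equation}
Let $\lambda$ be the eigenvalue of $A$ with $|\lambda|>1$, and
$u_k=(\lambda^k-\lambda^{-k})/(\lambda-\lambda^{-1})$. From
$A^k=u_kA-u_{k-1}I$ we get $b_k=b_1u_k$ and
\begin{equation}\label{e:phases}
\omega(nA^k,nA^l)=q(n)u_{k-l},\qquad q(n)=\omega(nA,n).
\end{equation}
Since $A$ has no rational eigenvector, $q(n)\neq0$ for $n\neq0$. For
$n=(h,0)$ we have $q(n)=-h^2b_1$.

\subsection{Systems of unitaries}
A {\em system with commutator $r$}, indexed by a finite set $S$, consists
of unitary operators $W_k$ on a Hilbert space such that
$$
W_kW_l=e(r_{kl})W_lW_k\qquad(k,l\in S).
$$
Here $r$ matters only modulo $1$. The adjoints $W_k^*$ have the same
commutator, the complex conjugates $\overline W_k$ have commutator $-r$,
and commutators add under tensor products. By \eqref{e:product} and
\eqref{e:phases}, the operators $\TN(nA^k)$, $0\leq k<t$, form a system
with commutator $q(n)u_{k-l}/N$. We also need the Weyl systems.

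\begin{lem}\label{l:weyl}
Let $\xi_k\in\C^d$. There is a system $V_k$ on a Hilbert space $\FF$, with
commutator $\im\ip{\xi_k,\xi_l}$, having the following properties.

i) For some unit vector $\Omega_0$ we have
$\ip{V_k}_{\Omega_0}=\exp(-\pi\|\xi_k\|^2/2)$ for all $k$.

ii) For every integer $L\geq1$ there are a subspace $\FF_0$ of dimension
$L^d$ and a unit vector $\Omega\in\overline\FF\otimes\FF_0$ with
$|\ip{\overline V_k\otimes V_k}_\Omega|\geq1-O(\|\xi_k\|^2/L)$ for all $k$.
The implied constant is absolute.
\end{lem}

\begin{proof}
By taking tensor products it suffices to treat $d=1$. Let $\FF$ have
orthonormal basis $e_0,e_1,\dots$, let $ae_s=\sqrt s\,e_{s-1}$ be the
annihilation operator, and put
$V_k=\exp(\sqrt\pi(\xi_ka^*-\bar\xi_ka))$. The commutation relation, and
(i) with $\Omega_0=e_0$, are standard.

For (ii) take $\Omega=\sum_sw_s\,e_s\otimes e_s$, with $w_s$ proportional
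to $\max(L-s,0)$. We have $\overline V_k\otimes V_k=\exp X$ with the
skew-adjoint generator
$$
X=\sqrt\pi\,\bar\xi_k(a^*\otimes1-1\otimes a)
+\sqrt\pi\,\xi_k(1\otimes a^*-a\otimes1).
$$
Now $\|X\Omega\|^2=2\pi|\xi_k|^2\sum_s(s+1)(w_s-w_{s+1})^2\ll|\xi_k|^2/L$,
and $\re\ip{\exp X}_\Omega\geq1-\frac12\|X\Omega\|^2$.
\end{proof}

\section{Small commutators imply scarring}\label{s:easy}

\begin{prop}\label{p:scar}
Let $S\subseteq\Z/t\Z$ have $|S|\geq\alpha t$, and let $M$ be a skew matrix
on $S$ with $M_{kl}\equiv q(n)u_{k-l}/N\bmod1$ and $\gamma(M)\leq\Gamma$.
Then $\UN(A)$ has a normalized eigenfunction $\psi$ with
$$
|\re\ip{\TN(2n)\psi,\psi}|\geq\tfrac14\alpha e^{-2\pi\Gamma}.
$$
\end{prop}

\begin{proof}
Put $T_k=\TN(nA^k)$ for $0\leq k<t$, and $\delta=e^{-\pi\Gamma/2}$. We
first find a state in which the $T_k$ have large means. By \eqref{a:skew}
and Lemma~\ref{l:weyl} there is a system $V_k$ with commutator $M$ and
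$\ip{V_k}_{\Omega_0}\geq\delta$. The unitaries
$Y_k=V_k\otimes\overline T_k$, $k\in S$, commute. All the operators
$\overline T_k\otimes T_k$ fix the vector of $\overline\HN\otimes\HN$
corresponding to the identity matrix. Testing on its tensor product with
$\Omega_0$ gives
$$
\Big\|\re\sum_{k\in S}Y_k\otimes T_k\Big\|\geq\delta|S|.
$$
By the spectral theorem, the left side equals
$\|\re\sum_{k\in S}\chi_kT_k\|$ for some scalars $\chi_k$ of modulus one.
So there is a unit vector $\phi\in\HN$ with
$\sum_{k\in S}|\ip{T_k}_\phi|\geq\delta|S|$, and hence
\begin{equation}\label{e:fourth}
\frac1t\sum_{k=0}^{t-1}|\ip{T_k}_\phi|^4\geq\alpha\delta^4.
\end{equation}

Next we remove the phases of these means. For $x\in(\Z/N\Z)^2$ let
$$
X(x)=\TN(x)\otimes\TN(x)\otimes\TN(-x)\otimes\TN(-x).
$$
This is well defined, and $X(x)X(y)=e(2\omega(x,y)/N)X(x+y)$. The operators
$\TN(2x)$ multiply by the same rule. Let $P$ be the average of $X(z)$ over
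the at most four classes $z$ with $2z=0$. It is a projection commuting with
every $X(x)$, and $X(x)P$ depends only on $2x$. Therefore
$\TN(2x)\mapsto X(x)P$ extends to a $*$-homomorphism on the span of the
$\TN(2x)$, and such a map does not increase norms. Moreover
$$
\ip{X(x)P}_{\phi^{\otimes4}}=\E_z|\ip{\TN(x+z)}_\phi|^4
\geq\tfrac14|\ip{\TN(x)}_\phi|^4.
$$
Together with \eqref{e:fourth}, this shows that the self-adjoint operator
$D=\re\frac1t\sum_{k=0}^{t-1}\TN(2nA^k)$ has norm at least
$\alpha\delta^4/4$. By \eqref{e:egorov}, $D$ commutes with $\UN(A)$, so
there is a joint eigenfunction $\psi$ with $|\ip D_\psi|=\|D\|$. Finally
$\ip D_\psi=\re\ip{\TN(2n)}_\psi$, again by \eqref{e:egorov}.
\end{proof}

\section{Measuring almost commuting operators}\label{s:measure}

The next lemma says that if the operators of a system almost commute, then
any part of their fluctuations which has a low-dimensional description can
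be turned into means. Implied constants in this section are absolute.

\begin{lem}\label{l:measure}
Let $W_k$, $k\in S$, be a system on $\HH$ with commutator $R$. Let $m\geq1$
be an integer and $0<\eps\leq1$, and suppose that
$m\E_{k,l}\dz{R_{kl}}^2\leq\eps^2$.

i) For every unit vector $\Psi\in\HH$ and every projection $\Pi$ of rank at
most $\eps^4m$, there is a unit vector $\phi$ with
$$
\E_k|\ip{W_k}_\phi|^2\geq\E_k\|\Pi W_k\Psi\|^2-O(\eps).
$$

ii) Let $V_k$ be unitaries on a space $\FF$, and let
$\Psi\in\HH\otimes\FF_0$ be a unit vector, where $\FF_0\subseteq\FF$ and
$\log\dim\FF_0\leq\eps^2m$. Then there is a unit vector
$\phi\in\HH\otimes\FF$ with
$$
\E_k|\ip{W_k\otimes1}_\phi|\,|\ip{1\otimes V_k}_\phi|
\geq\E_k|\ip{W_k\otimes V_k}_\Psi|-O(\eps).
$$
\end{lem}

\subsection{The measurement process}
For $l\in S$ and $\zeta\in\{\pm1,\pm i\}$ put
$K_{l,\zeta}=(1+\bar\zeta W_l)/\sqrt8$. Expanding the products gives
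$\sum_\zeta K_{l,\zeta}^*K_{l,\zeta}=1$ and, for every operator $X$,
\begin{equation}\label{e:kraus}
\sum_\zeta K_{l,\zeta}^*W_kK_{l,\zeta}=\theta_{kl}W_k,\qquad
\sum_\zeta\bar\zeta K_{l,\zeta}^*XK_{l,\zeta}=\tfrac12W_l^*X.
\end{equation}
Here $\theta_{kl}=(1+e(R_{kl}))/2$, so that
$$
1-|\theta_{kl}|^2=|1-\theta_{kl}|^2\leq\pi^2\dz{R_{kl}}^2.
$$

Define random unit vectors $\Psi_0=\Psi,\Psi_1,\dots,\Psi_m$ as follows.
Given $\Psi_j$, pick $l=l_{j+1}\in S$ uniformly and independently of the
past. Then pick $\zeta=\zeta_{j+1}$ with probability
$\|K_{l,\zeta}\Psi_j\|^2$, and let $\Psi_{j+1}$ be the normalization of
$K_{l,\zeta}\Psi_j$. In part (ii) the $K_{l,\zeta}$ act on the first
factor. Write $\ip X_j$ for $\ip X_{\Psi_j}$.

For fixed $j\leq m$ and $l_1,\dots,l_j$, let $J$ be the isometry which
sends $v$ to the tuple of all $4^j$ vectors
$K_{l_j,\zeta_j}\cdots K_{l_1,\zeta_1}v$. Operators act on such tuples
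componentwise, and $\ip{J^*XJ}_\Psi$ is the expectation of $\ip X_j$ over
the outcomes $\zeta_1,\dots,\zeta_j$. By \eqref{e:kraus},
\begin{equation}\label{e:kappa}
J^*W_kJ=\kappa_kW_k,\qquad\kappa_k=\prod_{s\leq j}\theta_{kl_s},\qquad
\E\E_k(1-|\kappa_k|^2)\leq\pi^2\eps^2.
\end{equation}

\subsection{Proof of part (i)}
Let $C^{(j)}_{kl}=\ip{W_l^*W_k}_j-\ip{W_l^*}_j\ip{W_k}_j$. Condition on
$\Psi_j$ and on $l_{j+1}=l$. By \eqref{e:kraus}, the random variable
$\ip{W_k}_{j+1}$ has mean $\theta_{kl}\ip{W_k}_j$, and its covariance with
$\zeta_{j+1}$ is
$\frac12(\ip{W_l^*W_k}_j-\theta_{kl}\ip{W_l^*}_j\ip{W_k}_j)$. Its variance
is at least the squared modulus of this covariance. Thus, conditionally,
$$
\E|\ip{W_k}_{j+1}|^2\geq|\ip{W_k}_j|^2+\tfrac18|C^{(j)}_{kl}|^2
-O(\dz{R_{kl}}^2).
$$
Average this and sum over $j<m$. As all means have modulus at most one, we
find $j<m$ with $\E\E_{k,l}|C^{(j)}_{kl}|^2\ll1/m$. Fix this $j$.

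Write $W_kJ\Psi=v_k+z_k$, where $v_k$ is obtained by multiplying each
component of $J\Psi$ by the corresponding value of $\ip{W_k}_j$. Then
$\|v_k\|^2$ and $\ip{z_k,z_l}$ are the expectations of $|\ip{W_k}_j|^2$ and
$C^{(j)}_{kl}$ over the outcomes. The projection $\Pi'=J\Pi J^*$ has rank
at most $\eps^4m$. By the Cauchy--Schwarz inequality for the
Hilbert--Schmidt norm,
$$
\E\E_k\|\Pi'z_k\|^2\leq(\eps^4m)^{1/2}
\big(\E\E_{k,l}|\ip{z_k,z_l}|^2\big)^{1/2}\ll\eps^2.
$$
By \eqref{e:kappa} we have
$\|W_kJ\Psi-\kappa_kJW_k\Psi\|^2=1-|\kappa_k|^2$. Applying $\Pi'$ gives
$$
|\kappa_k|\,\|\Pi W_k\Psi\|\leq\|v_k\|+\|\Pi'z_k\|+(1-|\kappa_k|^2)^{1/2}.
$$
Taking mean squares, we get
$\E\E_k|\ip{W_k}_j|^2\geq\E_k\|\Pi W_k\Psi\|^2-O(\eps)$. So some value of
$\Psi_j$ serves as $\phi$. \qed

\subsection{Proof of part (ii)}
Let $\rho_j$ be the reduced density matrix of $\Psi_j$ on $\FF_0$, and
$H(\rho)=-\tr\rho\log\rho$. Since the measurements act on the other factor,
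$\rho_j$ is a martingale. Hence $\E H(\rho_j)-\E H(\rho_{j+1})$ is the
expected relative entropy of $\rho_{j+1}$ with respect to $\rho_j$. The
quantum Pinsker inequality \cite[Chapter~5]{Wa} bounds this relative
entropy from below by $\frac12\|\rho_{j+1}-\rho_j\|_1^2$. Since
$0\leq H\leq\eps^2m$, there is $j<m$ with
$\E\|\rho_{j+1}-\rho_j\|_1\ll\eps$.

Condition on $\Psi_j$ and on $l_{j+1}=l$, and omit the tensor signs. The
second identity in \eqref{e:kraus} gives
$$
\ip{W_l^*V_l^*}_j-\ip{W_l^*}_j\ip{V_l^*}_j
=2\E\big[\bar\zeta_{j+1}(\ip{V_l^*}_{j+1}-\ip{V_l^*}_j)\big],
$$
and the right side has modulus at most $2\E\|\rho_{j+1}-\rho_j\|_1$.
Removing the conditioning,
$$
\E\E_k|\ip{W_k}_j|\,|\ip{V_k}_j|\geq\E\E_k|\ip{W_kV_k}_j|-O(\eps).
$$
Finally $J^*W_kV_kJ=\kappa_kW_kV_k$, so by \eqref{e:kappa} the right side
is at least $\E_k|\ip{W_kV_k}_\Psi|-O(\eps)$. Again some value of $\Psi_j$
serves as $\phi$. \qed

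\section{Scarring implies small commutators}\label{s:structure}

This section is devoted to the following result.

\begin{thm}\label{structure thm}
For $j=1,2,\dots$ let $G_j$ be a finite cyclic group and
$c_j:G_j\to\R/\Z$ an odd function. Suppose that for some $\beta>0$ and
every $j$ there are a system indexed by $G_j$ with commutator $c_j(k-l)$,
and a unit vector $\psi$ with $|\ip{W_k}_\psi|^2\geq\beta$ for all $k$.

Then there are $\alpha,\Gamma>0$ such that for infinitely many $j$ there
exist $S\subseteq G_j$ and a skew matrix $M$ on $S$ with
$$
|S|\geq\alpha|G_j|,\qquad\gamma(M)\leq\Gamma,\qquad
M_{kl}\equiv c_j(k-l)\bmod1.
$$
\end{thm}

\subsection{Expanding the commutator}
Consider a system with commutator $r$, and a unit vector $\psi$ for which
all the means $a_k=\ip{W_k}_\psi$ are nonzero. The vectors
$$
x_k=a_k^{-1}W_k\psi-\psi,\qquad x_k'=\bar a_k^{-1}W_k^*\psi-\psi
$$
are orthogonal to $\psi$ and have squared norm $|a_k|^{-2}-1$. Taking the
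mean of the relation $W_l^*W_k=e(r_{kl})W_kW_l^*$ gives
\begin{equation}\label{e:basic}
1+\ip{x_k,x_l}=e(r_{kl})\big(1+\ip{x_l',x_k'}\big).
\end{equation}
For a projection $P$, put $y_k=(1-P)x_k$, $y_k'=(1-P)x_k'$ and
$$
\mu_P(k)=\|Px_k\|^2+\|Px_k'\|^2,\qquad
D_{kl}=\big(|\ip{y_k,y_l}|^2+|\ip{y_k',y_l'}|^2\big)^{1/2}.
$$

\begin{lem}\label{l:expand}
Suppose that $\|x_k\|^2+\|x_k'\|^2\leq B$ and $\mu_P(k)\leq\frac12$ for all
$k$ in a set $T$. Then there are skew matrices $M$, $\widetilde M$ on $T$
with $\gamma(M)\leq1$, $\gamma(\widetilde M)\leq B+1$ and
\begin{equation}\label{e:expand}
\dz{r_{kl}-M_{kl}}\ll D_{kl},\qquad
\dz{r_{kl}-\widetilde M_{kl}}\ll D_{kl}^2,
\end{equation}
with absolute constants. Moreover, for every $\eta>0$, every nonempty
$Q\subseteq T$ has a subset $Q'$ with $|Q'|\gg_{B,\eta}|Q|$ and
$\E_{k,l\in Q'}\dz{r_{kl}-M_{kl}}^2\leq\eta$.
\end{lem}

\begin{proof}
Let $p,p',z,z'$ be the Hermitian matrices with entries $\ip{Px_k,Px_l}$,
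$\ip{Px_l',Px_k'}$, $\ip{y_k,y_l}$, $\ip{y_l',y_k'}$. Define, entry by
entry,
$$
M=\frac1{2\pi}\im\big(\log(1+p)-\log(1+p')\big),\quad
\widetilde M=M+\frac1{2\pi}\im\Big(\frac z{1+p}-\frac{z'}{1+p'}\Big).
$$
These matrices are skew. We have $\gamma(p),\gamma(p')\leq\frac12$ and
$\gamma(z),\gamma(z')\leq B$. The bounds for $\gamma(M)$ and
$\gamma(\widetilde M)$ follow from \eqref{a:product} on expanding in power
series. By \eqref{e:basic}, $1+p+z=e(r)(1+p'+z')$. Taking logarithms proves
\eqref{e:expand} when $D_{kl}\leq\frac14$, and otherwise it is trivial.

For the last claim let $v_k=(Px_k,Px_k',y_k,y_k')$, so that
$\|v_k\|^2\leq B$, and let $\delta>0$. We look for $Q'$ on which
\begin{equation}\label{e:flat}
\E_k|\ip{v_k-v,w}|^2\leq\delta\quad\text{for all unit vectors }w,
\qquad v=\E_kv_k.
\end{equation}
If this fails on $Q$, then for a suitable $w$ the variable
$X=\re\ip{v_k-v,w}$ has $\E_kX^2\geq\delta/2$, and so
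$(\E_k|X|)^2\geq\delta':=\delta^2/(16B)$. Split $Q$ according to the sign
of $X$, into parts with relative sizes $\pi_\pm$ and mean vectors $v_\pm$.
Then
$$
\sum_\pm\pi_\pm(\|v_\pm\|^2-\|v\|^2)=\sum_\pm\pi_\pm\|v_\pm-v\|^2
\geq\delta'.
$$
So one part has relative size at least $\delta'/(2B)$, and passing to it
increases $\|v\|^2$ by at least $\delta'/2$. After at most $2B/\delta'$
such steps we reach a set $Q'$ satisfying \eqref{e:flat}.

By \eqref{e:flat}, each of $p,p',z,z'$ differs on $Q'\times Q'$ from a
nonnegative constant by an error of mean square $O(B\delta)$. (The constant
is the squared norm of the corresponding component of $v$.) Both
$\dz{r_{kl}}$ and $|M_{kl}|$ are bounded by a constant times the sum of the
moduli of these four errors. It remains to take $\delta$ small.
\end{proof}

\subsection{Extremal systems}
We now start the proof of Theorem~\ref{structure thm}, and suppress the
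index $j$. A {\em family} consists of the following data, given for
infinitely many $j$: a set $S\subseteq G$, a skew matrix $M^0$ on $S$, a
system indexed by $S$ with commutator
$$
r_{kl}=c(k-l)-M^0_{kl},
$$
and a unit vector $\psi$. We require that $|S|/|G|$ be bounded away from
zero, and $\gamma(M^0)$ be bounded, independently of $j$. The family has
{\em level} $\beta$ if $|a_k|^2\geq\beta$ for all $j$ and all $k\in S$.

Let $\beta^*$ be the supremum of the levels of all families. It is positive
by hypothesis. A family may be restricted to subsets of positive density,
so for every family and every $\eps>0$,
\begin{equation}\label{e:maximal}
\#\{k\in S:|a_k|^2>\beta^*+\eps\}=o(|S|)\qquad(j\to\infty).
\end{equation}

If some family has level $\frac45$, then Lemma~\ref{l:expand} applies to it
with $P=1$ and $D=0$. It gives $c(k-l)\equiv M^0_{kl}+M_{kl}$ on $S$, and
the theorem follows. So we assume that $\beta^*\leq\frac45$ and seek a
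contradiction.

Call a nonempty set $T\subseteq S$ {\em $(\mu,\Gamma,\eta)$-good} if there
are an integer $d\geq1$, a projection $P$ of rank at most $d$, and a skew
matrix $M$ on $T$ such that
$$
\mu_P(k)\geq\mu\quad(k\in T),\qquad\gamma(M)\leq\Gamma,\qquad
\E_{k,l\in T}\dz{r_{kl}-M_{kl}}^2\leq\frac\eta d.
$$
We first show that a family of nearly maximal level has no dense good sets,
and then construct such sets.

\begin{prop}\label{p:increment}
For every $\mu>0$ there is $\eps(\mu)>0$, and for every $\Gamma\geq1$ there
is $\eta(\mu,\Gamma)>0$, with the following property. In a family of level
$\beta^*-\eps(\mu)$, the largest $(\mu,\Gamma,\eta(\mu,\Gamma))$-good set
has size $o(|G|)$.
\end{prop}

\begin{proof}
Let $\eps=\eps(\mu)$ be small. Implied constants depend only on $\beta^*$.
Choose integers
$$
L\geq\Gamma/\eps,\qquad\Lambda\geq2\eps^{-4}+\eps^{-2}\log L,\qquad
I\geq16\Lambda\Gamma^2\eps^{-2},
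$$
and put $\eta=\eps^2/(16\Lambda2^I)$. Suppose that for infinitely many $j$
there is a good set $T$ of density bounded away from zero, with data
$d,P,M$.

{\em Step 1: truncation.} Write $M$ in the normal form \eqref{a:normal}, and
let $M^{[n]}$ be the sum of the first $n$ terms. As the $s_\nu$ decrease
and $2\sum s_\nu\leq\Gamma$,
$$
\sum_{i\geq0}2^id\,\E_{k,l}\big(M_{kl}-M^{[2^id]}_{kl}\big)^2
\leq4\sum_\nu\nu s_\nu^2\leq4\Big(\sum_\nu s_\nu\Big)^2\leq\Gamma^2.
$$
Choose $i<I$ for which the summand is at most $\eps^2/(16\Lambda)$. Put
$$
d'=2^id,\qquad m=\Lambda d',\qquad M'=M^{[d']},\qquad R=r-M'.
$$
Then $m\E_{k,l}\dz{R_{kl}}^2\leq\eps^2/4$. Also
$M'_{kl}=\im\ip{\xi_k,\xi_l}$ with $\xi_k\in\C^{d'}$ and
$\E_k\|\xi_k\|^2\leq\Gamma$. Remove from $T$ the indices with
$\|\xi_k\|^2>2\Gamma$, which form at most half of it. We now have
$$
\gamma(M')\leq2\Gamma,\qquad m\E_{k,l}\dz{R_{kl}}^2\leq\eps^2.
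$$
In particular, systems on $T$ with commutator $R$, together with any unit
vectors, form a family. So \eqref{e:maximal} applies to them.

{\em Step 2: a system with commutator $M'$ and means close to one.} Take
$V_k$ and $\Omega$ from Lemma~\ref{l:weyl}(ii). The system
$W_k\otimes\overline V_k$ has commutator $R$, and
$$
|\ip{W_k\otimes\overline V_k\otimes V_k}_{\psi\otimes\Omega}|
\geq\sqrt{\beta^*}-O(\eps).
$$
Since $\log\dim\FF_0=d'\log L\leq\eps^2m$, Lemma~\ref{l:measure}(ii) gives a
unit vector $\phi$ with
$$
\E_k|\ip{W_k\otimes\overline V_k\otimes1}_\phi|\,|\ip{V_k'}_\phi|
\geq\sqrt{\beta^*}-O(\eps),\qquad V_k'=1\otimes1\otimes V_k.
$$
By \eqref{e:maximal}, the first factor is at most $\sqrt{\beta^*}+O(\eps)$
for all but $o(|T|)$ indices. So for large $j$,
\begin{equation}\label{e:nearone}
\E_k|\ip{V_k'}_\phi|\geq1-O(\eps).
\end{equation}

{\em Step 3: increasing the means.} Replacing all $W_k$ by their adjoints
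if necessary, we may assume that $\E_k\|Px_k\|^2\geq\mu/2$. The system
$W_k'=W_k\otimes\overline{V_k'}$ has commutator $R$. Let
$\Psi=\psi\otimes\bar\phi$. Let $\Pi$ be the projection onto the vectors
$v\otimes\bar\phi$ with $v$ in the span of $\psi$ and the range of $P$. Its
rank is at most $d+1\leq\eps^4m$, and
$$
\|\Pi W_k'\Psi\|^2\geq|a_k|^2(1+\|Px_k\|^2)\,|\ip{V_k'}_\phi|^2.
$$
By \eqref{e:nearone} and Lemma~\ref{l:measure}(i), some unit vector $\phi'$
satisfies
$$
\E_k|\ip{W_k'}_{\phi'}|^2\geq\beta^*(1+\mu/2)-O(\eps).
$$
If $\eps$ is small in terms of $\mu$ and $\beta^*$, this contradicts
\eqref{e:maximal}.
\end{proof}

\subsection{Finding a good set}
We choose constants in the following order. Put $B=4/\beta^*$,
$\mu_0=\frac25$ and $\eta_0=\eta(\mu_0,B+1)$. Let $\tau>0$ be small in
terms of $B$ and $\eta_0$, and put $\mu_1=\tau^2/B$. Fix a family of level
$$
\beta^*-\min\big(\eps(\mu_0),\eps(\mu_1),\beta^*/2\big).
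$$
By \eqref{e:maximal} we may assume that $|a_k|^2\leq\frac56$ on $S$, so that
$$
\mu_0\leq\|x_k\|^2+\|x_k'\|^2\leq B\qquad(k\in S).
$$
Say that $|S|\geq\alpha|G|$ and $\gamma(M^0)\leq\Gamma_0$ in this family,
and put
$$
\eta_1=\min\big(\eta(\mu_0,2\Gamma_0+1),\eta(\mu_1,1)\big).
$$
For every $j$ we shall find a set, of density bounded below independently
of $j$, which is good for one of the triples
$$
(\mu_0,2\Gamma_0+1,\eta_1),\qquad(\mu_0,B+1,\eta_0),\qquad(\mu_1,1,\eta_1).
$$
This will contradict Proposition~\ref{p:increment}.

For nonempty $T\subseteq S$, let $d(T)\geq1$ be the least rank of a
projection $P$ with $\mu_P\geq\mu_0$ on $T$. For $n\geq0$, let $P(T,n)$ be
the projection onto $n$ leading eigenvectors of the positive operator
$$
v\mapsto\E_{k\in T}\big(\ip{v,x_k}x_k+\ip{v,x_k'}x_k'\big).
$$
Its trace is at most $B$, so the remaining eigenvalues are at most
$B/(n+1)$. Hence for $P=P(T,n)$ and every $k$,
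\begin{equation}\label{e:tail}
\E_{l\in T}D_{kl}^2\leq\frac{B^2}{n+1}.
\end{equation}

Let $T_0$ minimize $d(T)$ among the sets $T\subseteq S$ with
$|T|\geq|S|/2$. For as long as possible, choose $T_{i+1}\subseteq T_i$ with
$$
|T_{i+1}|\geq|T_i|/2,\qquad d(T_{i+1})\leq d(T_i)/8.
$$
Let $i_0$ be large in terms of $\alpha$, $B$ and $\eta_1$.

\subsubsection{The chain reaches $T_{i_0}$}
Take $P=P(S,d(T_0)-1)$. By the choice of $T_0$, the set
$S'=\{k\in S:\mu_P(k)<\mu_0\}$ contains more than half of $S$.
Lemma~\ref{l:expand} and \eqref{e:tail} give a skew matrix $M$ on $S'$ with
$\gamma(M)\leq1$ and
$$
\E_{k,l\in S'}\dz{r_{kl}-M_{kl}}^2\ll B^2/d(T_0).
$$
We move this estimate to $T_{i_0}$ by a translation. By averaging, there is
$g\in G$ such that $T=T_{i_0}\cap(S'+g)$ satisfies
$|T|\geq\alpha2^{-i_0-1}|S'|$. On $T$ put
$$
M'_{kl}=M_{k-g,l-g}+M^0_{k-g,l-g}-M^0_{kl}.
$$
Then $\gamma(M')\leq2\Gamma_0+1$. Since $c(k-l)$ is unchanged by the
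translation, $r_{kl}-M'_{kl}\equiv r_{k-g,l-g}-M_{k-g,l-g}$. Therefore
$$
\E_{k,l\in T}\dz{r_{kl}-M'_{kl}}^2\ll\frac{4^{i_0}B^2}{\alpha^2d(T_0)}
\leq\frac{2^{-i_0}B^2}{\alpha^2d(T_{i_0})}.
$$
So $T$ is $(\mu_0,2\Gamma_0+1,\eta_1)$-good, with $d=d(T_{i_0})$.

\subsubsection{The chain stops at $T_i$ with $i<i_0$}
Put $d=d(T_i)$ and $P=P(T_i,\lfloor d/8\rfloor)$. As the chain cannot be
continued, the set $T=\{k\in T_i:\mu_P(k)<\mu_0\}$ contains more than half
of $T_i$. Let $M$ and $\widetilde M$ be the matrices on $T$ given by
Lemma~\ref{l:expand}. By \eqref{e:tail},
\begin{equation}\label{e:tail2}
\E_{l\in T}D_{kl}^2\leq16B^2/d\qquad(k\in T).
\end{equation}

We remove clusters from $T$ one at a time. Suppose that for some remaining
$k$ there are at least $\tau^2|T|/d$ remaining indices $l$ with
$D_{kl}\geq\tau$. Then we declare the set of all these $l$ to be a cluster,
with {\em center} $k$, and remove it. When no such $k$ is left, let $T'$ be
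the remaining set.

\subsubsection{The diffuse case}
Suppose that $|T'|\geq|T|/2$. For pairs with $D_{kl}<\tau$ we use the second
bound in \eqref{e:expand} and \eqref{e:tail2}. The other pairs form a
proportion $O(\tau^2/d)$ of $T'\times T'$. Hence
$$
\E_{k,l\in T'}\dz{r_{kl}-\widetilde M_{kl}}^2\ll\tau^2B^2/d.
$$
Since $d(T')\leq d$, the set $T'$ is $(\mu_0,B+1,\eta_0)$-good by the choice
of $\tau$.

\subsubsection{The clustered case}
Otherwise the clusters $Q_1,\dots,Q_s$ cover more than half of $T$. By
construction and \eqref{e:tail2},
$$
\frac{\tau^2|T|}d\leq|Q_\nu|\leq\frac{16B^2|T|}{\tau^2d},
\qquad\text{so}\qquad\frac{\tau^2d}{32B^2}\leq s\leq\frac d{\tau^2}.
$$
By the last part of Lemma~\ref{l:expand}, there are sets
$Q_\nu'\subseteq Q_\nu$ with $|Q_\nu'|\gg_{B,\eta_1}|Q_\nu|$ on which the
mean of $\dz{r-M}^2$ is at most $\eta_1/4$. This matrix vanishes on the
diagonal, so passing to a random subset of prescribed size does not
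increase the expected value of its mean. We may therefore shrink all the
$Q_\nu'$ to the size of the smallest one. Their union then has size
$\gg|T|$, and by \eqref{e:expand} and \eqref{e:tail2} the mean of
$\dz{r-M}^2$ over the union is at most $K/s$. Here $K\geq1$ and the implied
constant depend only on $B$, $\tau$ and $\eta_1$.

Let $s'=\max(1,\lfloor\eta_1s/(4K)\rfloor)$; we may assume $\eta_1\leq1$,
so $s'\leq s$. Let $T''$ be the union of $s'$ of the sets $Q_\nu'$, chosen
at random. Then $|T''|\gg|T|$. Consider the mean of $\dz{r-M}^2$ over
$T''\times T''$. Pairs lying in the same cluster contribute at most
$\eta_1/(4s')$. If $s'=1$ there are no other pairs. If $s'>1$, the other
pairs have expected contribution at most $K/s\leq\eta_1/(4s')$. So for some
choice of $T''$,
$$
\E_{k,l\in T''}\dz{r_{kl}-M_{kl}}^2\leq\frac{\eta_1}{2s'}.
$$
Let $P''$ be the projection onto the span of the vectors $y_k,y_k'$, where
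$k$ runs over the centers of the chosen clusters. Its rank is at most
$2s'$. If $l\in T''$ lies in the cluster with center $k$, then
$$
\tau^2\leq D_{kl}^2=|\ip{y_k,x_l}|^2+|\ip{y_k',x_l'}|^2\leq B\mu_{P''}(l).
$$
Thus $T''$ is $(\mu_1,1,\eta_1)$-good. This completes the proof of
Theorem~\ref{structure thm}. \qed

\section{Passing to least residues}\label{s:residues}

\subsection{Integer matrices}
Balla, Hambardzumyan and Tomon \cite{BHT} proved that a Boolean matrix of
bounded factorization norm has a constant submatrix of proportional size.
We need a variant for principal submatrices. The idea of deleting indices
and projecting the remaining vectors is taken from their work.

\begin{lem}\label{l:integer}
Let $Z$ be a skew matrix on $S$ with integer entries and
$\gamma(Z)\leq\Gamma$. Then $Z$ vanishes on $S'\times S'$ for some
$S'\subseteq S$ with $|S'|\gg_\Gamma|S|$.
\end{lem}

\begin{proof}
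We may assume that $\Gamma\geq1$. By \eqref{a:skew}, $Z_{kl}=\im z_{kl}$,
where $z_{kl}=\ip{\xi_k,\xi_l}$ and $\|\xi_k\|^2\leq\Gamma$. Fix an integer
$Q>\Gamma$, and put
$$
K=2\Gamma Qe^{4\pi\Gamma},\qquad p_k=\exp(-K\|\xi_k\|^2).
$$
The function
$$
\Phi(z)=|z|^2\sum_{\nu=1}^{Q-1}
\exp\Big(\pi\big(1+\tfrac\nu Q\big)z+\pi\big(1-\tfrac\nu Q\big)\bar z\Big)
=|z|^2e^{2\pi\re z}\sum_{\nu=1}^{Q-1}e\Big(\frac{\nu\im z}Q\Big)
$$
is a power series in $z,\bar z$ with nonnegative coefficients. By Schur's
product theorem, $\sum_{k,l}p_kp_l\Phi(z_{kl})\geq0$. At $z=z_{kl}$ the last
sum over $\nu$ equals $Q-1$ if $Z_{kl}=0$. Otherwise it equals $-1$, and
$|z_{kl}|\geq1$. Hence
$$
\sum_{Z_{kl}\neq0}p_kp_l\leq\frac K{2\Gamma}\sum_{Z_{kl}=0}p_kp_l|z_{kl}|^2.
$$
If $Z\neq0$, it follows that for some $l$,
\begin{equation}\label{e:pivot}
\sum_{k:Z_{kl}\neq0}p_k<\frac K\Gamma\sum_{k:Z_{kl}=0}p_k|z_{kl}|^2.
\end{equation}
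In particular $\xi_l\neq0$. Delete the indices $k$ with $Z_{kl}\neq0$, and
project the remaining vectors onto the orthogonal complement of $\xi_l$.
Their inner products with $\xi_l$ were real, so the numbers
$\im\ip{\xi_k,\xi_{k'}}$ do not change. Each $\|\xi_k\|^2$ drops by at least
$|z_{kl}|^2/\Gamma$. By \eqref{e:pivot}, the sum of the $p_k$ therefore
increases.

The number of nonzero vectors has decreased, so after finitely many such
steps we reach a set $S'$ on which $Z$ vanishes. Since always $p_k\leq1$,
we have $|S'|\geq e^{-K\Gamma}|S|$.
\end{proof}

\subsection{Using hyperbolicity}

\begin{lem}\label{l:reduce}
Let $S\subseteq\Z/t\Z$ have $|S|\geq\alpha t$, and let $M$ be a skew matrix
on $S$ with $M_{kl}\equiv hb_{k-l}/N\bmod1$ and $\gamma(M)\leq\Gamma$. Then
there is $S'\subseteq S$ with $|S'|\gg_{A,\alpha,\Gamma}t$ on which
$\gamma(M)\leq\frac14$.
\end{lem}

\begin{proof}
Choose $\ell\geq1$ so that $|\tr A^a|\geq8\Gamma$ for all $a\geq\ell$. By
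the Cauchy--Schwarz inequality, two of the translates $S+j\ell$,
$0\leq j\leq2/\alpha$, have at least $\alpha^2t/2$ common elements. So for
some $a\in[\ell,2\ell/\alpha]$, the set $S_1=S\cap(S-a)$ has at least
$\alpha^2t/2$ elements. On $S_1$ define the skew matrix
$$
Z_{kl}=(\tr A^a)M_{kl}-M_{k+a,l}-M_{k,l+a}.
$$
Since $b_{k+a}+b_{k-a}=(\tr A^a)b_k$, its entries are integers. Also
$\gamma(Z)\leq(|\tr A^a|+2)\Gamma$. On the set $S'\subseteq S_1$ given by
Lemma~\ref{l:integer} we have $Z=0$, and so
$\gamma(M)\leq2\Gamma/|\tr A^a|\leq\frac14$ there.
\end{proof}

\subsection{Proof of Theorem~\ref{main thm}}
Consider the following condition on $\CN$.
\begin{quote}
$(*)$ There are $h\geq1$ and $\alpha,\Gamma>0$ such that the hypothesis of
Lemma~\ref{l:reduce} holds, with some $S$ and $M$, for infinitely many
$N\in\CN$.
\end{quote}
We show that it is equivalent to the negation of each side of the theorem.

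Suppose that QUE fails along $\CN$. Since $\sum|\widehat f(n)|<\infty$,
there are $n\neq0$ and $\beta>0$ such that for infinitely many $N\in\CN$
some normalized eigenfunction has $|\ip{\TN(n)}_\psi|^2\geq\beta$. By
\eqref{e:egorov}, all the operators $\TN(nA^k)$ have the same mean in
$\psi$. Apply Theorem~\ref{structure thm} with $G=\Z/t\Z$ and
$c(k)=q(n)u_k/N$, and multiply the resulting matrix by $\pm b_1$. This gives
$(*)$ with $h=|q(n)|$. Conversely, if $(*)$ holds, then
Proposition~\ref{p:scar} with $n=(h,0)$ and the matrix $-hM$ shows that QUE
fails.

Next, assume $(*)$. On the set $S'$ of Lemma~\ref{l:reduce}, \eqref{a:trace}
gives $|M_{kl}|\leq\frac14$ and $\|M\|_1\leq|S'|$. So
$M_{kl}=\{hb_{k-l}/N\}$ there, and $\sigma_h(N)$ does not tend to zero.
Conversely, suppose that $\sigma_h(N)\geq\alpha$, and let $S$ attain the
maximum. Subtracting from the matrix $(\{hb_{k-l}/N\})$ its transpose gives
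a skew matrix congruent to $2hb_{k-l}/N$, of trace norm at most $2|S|$. By
the last statement of the Appendix, it has $\gamma\leq4$ on at least half
of $S$. So if $\sigma_h(N)$ does not tend to zero, then $(*)$ holds with
$2h$ in place of $h$. \qed

\medskip
{\bf Remark:} Sections~\ref{s:easy}--\ref{s:structure} use neither
hyperbolicity nor the dimension, except that the factor $\frac14$ in
Proposition~\ref{p:scar} becomes $4^{-g}$ on $\mathbf T^{2g}$. So for any
$A\in Sp(2g,\Z)$ with $A\equiv I\bmod2$, quantized as in \cite{KORS}, QUE
fails along $\CN$ if and only if $(*)$ holds with $hb_{k-l}$ replaced by
$\omega(nA^k,nA^l)$ for some fixed $n\neq0$. Kelmer's scars \cite{Ke}, which
come from invariant isotropic subspaces, correspond to $M=0$.

\subsection{Proof of Corollary~\ref{main cor}}
i) By a diagonal argument, it suffices to show that for fixed $h$ and
$\alpha$ the integers with $\sigma_h(N)\geq\alpha$ have density zero. For
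such $N$, the preceding proof and Lemma~\ref{l:reduce} give a set $S'$ with
$|S'|>t/J$ on whose differences $\dz{2hb_k/N}\leq\frac14$. Here $J$ is an
integer depending only on $A$ and $\alpha$. For any integer $k$, two of the
sets $S'+jk$, $0\leq j\leq J$, must meet. So
\begin{equation}\label{e:return}
\dz{2hb_{jk}/N}\leq\tfrac14\quad\text{for some }1\leq j\leq J.
\end{equation}

Fix $s$, and take $k_i=(J+1)^i\lceil2\log x/\log|\lambda|\rceil$ for
$0\leq i<s$. Any fixed nontrivial integer combination $Y$ of the $sJ$
numbers $2hb_{jk_i}$ is dominated by a single term, so that
$x^2\ll|Y|\leq x^{O(1)}$. In this range van der Corput's estimates
\cite[Chapter~2]{GK} give $\sum_{x<N\leq2x}e(Y/N)=o(x)$. By Weyl's
criterion, the vectors $(2hb_{jk_i}/N)_{i,j}$, $x<N\leq2x$, become uniformly
distributed modulo $1$. Hence the proportion of these $N$ satisfying
\eqref{e:return} for every $k=k_i$ is $(1-2^{-J})^s+o(1)$. Now let $s$ grow.

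ii) Condition $(*)$ is unaffected if $t$ is replaced by any multiple: one
either pulls $S$ back, or keeps one element of $S$ in each class modulo $t$
that it meets. Working modulo $at$, and restricting $S$ to a residue class
modulo $a$, we see that $(*)$ for $A$ implies $(*)$ for $A^a$. The converse
follows on replacing $S$ by $aS$. Two cat maps with the same field have
powers with the same eigenvalues, because the unit group has rank one. The
sequences $b_k$ of these powers are nonzero integer multiples of the same
sequence $u_k$. Since $h$ may be replaced by any multiple in $(*)$, the two
conditions are equivalent. \qed

\section{Scars with large order}\label{s:scars}

\subsection{A sufficient condition}

\begin{lem}\label{l:rank}
Let $N$ be large, and suppose that $\dz{b_{k-l}/N}\leq1/(5\sqrt{\log N})$
for all $k,l\in S$. Then $M=(\{b_{k-l}/N\})_{k,l\in S}$ is skew and
$\|M\|_1\leq|S|$.
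\end{lem}

\begin{proof}
The matrix is skew because $b_{-k}=-b_k$ and its entries are small. The
integer matrix $(b_{k-l})$ has rank at most two, and $M$ differs from
$(b_{k-l}/N)$ by an integer matrix. By multilinearity, every minor of $M$
lies in $N^{-2}\Z$. Let $d=\lceil3\log N\rceil$. By Hadamard's inequality,
a minor of size $d$ has modulus at most $e^{-d}<N^{-2}$, so it vanishes.
Thus $M$ has rank less than $d$, and
$\|M\|_1\leq\sqrt d\,|S|\max|M_{kl}|\leq|S|$.
\end{proof}

\subsection{Products of cyclotomic polynomials}
Let $\Phi_n$ be the $n$-th cyclotomic polynomial. For a finite set $\CM$ of
integers $n\geq3$ put
$$
F_\CM(z)=(1+z)\prod_{n\in\CM}\Phi_n(z).
$$
This polynomial is palindromic, has simple roots, and has {\em odd} degree.

\begin{lem}\label{l:cyclotomic}
There is $c>0$ such that for every large integer $y$ there are at least
$e^{cy}$ sets $\CM\subseteq\{3,\dots,2y\}$ with the following properties.
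The product of the primes in $\CM$ is at least $e^{cy}$, and all Taylor
coefficients of $1/F_\CM$ at $0$ have modulus at most
$\exp(O(\sqrt y\log^3y))$.
\end{lem}

\begin{proof}
We choose $\CM$ at random, with probabilities taken from the Gaussian
binomial coefficients
$$
\prod_{j=1}^m\frac{1-z^{m+j}}{1-z^j}
=\prod_{n\geq2}\Phi_n(z)^{\lfloor2m/n\rfloor-2\lfloor m/n\rfloor}.
$$
The exponents on the right are $0$ or $1$. Let $\rho_n$ be the average of
the exponent of $\Phi_n$ over $1\leq m\leq y$. Expanding the logarithms, we
find for $|z|<1$ that
$$
\sum_n\rho_n\log|\Phi_n(z)|=\sum_{k\geq1}\frac{H(z^k)}k,\qquad
H(w)=\frac1y\sum_{m=1}^y\re\frac{w(1-w^m)^2}{1-w}.
$$

We claim that $H\geq-4$ on the closed unit disc. As $H$ is harmonic and
$H(\bar w)=H(w)$, it suffices to take $w=e^{i\varphi}$ with
$0<\varphi<\pi$. Then $w/(1-w)=-\frac12+\frac i2\cot\frac\varphi2$, so
$H(w)\geq-2+\frac1{2y}\Sigma\cot\frac\varphi2$, where
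\begin{align*}
\Sigma&=\sum_{m=1}^y(2\sin m\varphi-\sin2m\varphi)\\
&=\cot\tfrac\varphi2\,(1-\cos y\varphi)
-\tfrac12\cot\varphi\,(1-\cos2y\varphi)
+\sin y\varphi-\tfrac12\sin2y\varphi.
\end{align*}
We have $\cot\varphi\leq\frac12\cot\frac\varphi2$ and
$0\leq1-\cos2y\varphi\leq4(1-\cos y\varphi)$. So the first two terms have a
nonnegative sum, and $\Sigma\geq-2y\varphi$. The claim follows from
$\cot\frac\varphi2\leq2/\varphi$.

Now let $|z|=1-y^{-4}$. Using the claim for $k\leq y^5$, and
$|H(w)|\leq2y|w|$ for larger $k$, we get
$$
\sum_n\rho_n\log|\Phi_n(z)|\geq-O(\log y).
$$
Put each $n\in[3,2y]$ into $\CM$ independently with probability $\rho_n$.
By the M\"obius product formula for $\Phi_n$ we have
$|\log|\Phi_n(z)||\leq4\tau(n)\log y$, where $\tau$ is the divisor function.
Thus $\E\log|F_\CM(z)|\geq-O(\log y)$. Since
$\sum_{n\leq2y}\tau(n)^2\ll y\log^3y$, Hoeffding's inequality shows that for
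a suitable absolute $C$,
\begin{equation}\label{e:lower}
\log|F_\CM(z)|\geq-C\sqrt y\log^3y
\end{equation}
with probability at least $1-y^{-3}$. So with probability $1-o(1)$,
\eqref{e:lower} holds at all the points $z=(1-y^{-4})\zeta$ with $\zeta$ a
root of unity of order at most $2y$.

There are $O(y^2)$ such roots of unity, at mutual distances $\gg y^{-2}$.
If $\zeta$ is a root of $F_\CM$ and $z=(1-y^{-4})\zeta$, then
$|z-\zeta'|\leq(1+O(y^{-2}))|\zeta-\zeta'|$ for every other root $\zeta'$.
Therefore $|F_\CM(z)|\ll|F_\CM'(\zeta)|$. By partial fractions, the Taylor
coefficients of $1/F_\CM$ have modulus at most
$\sum_\zeta|F_\CM'(\zeta)|^{-1}$, and \eqref{e:lower} gives the required
bound.

Finally, $\frac14\leq\rho_n\leq\frac34$ for $y<n\leq3y/2$. So with
probability $1-o(1)$, the set $\CM$ contains at least an eighth of the
primes in this interval, and their product is at least $e^{cy}$. Also no
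single set has probability greater than $(3/4)^{\lfloor y/2\rfloor}$, which
gives the lower bound for the number of sets.
\end{proof}

\subsection{Proof of Theorem~\ref{scar thm}}
Let $y$ be large and $L=2\lceil\sqrt y\log^4y\rceil$. For a set $\CM$ as in
Lemma~\ref{l:cyclotomic}, write $F=F_\CM$ and $D=\deg F$, and put
$$
N=\lambda^{-LD}F(\lambda^{2L})=\lambda^{LD}F(\lambda^{-2L}).
$$
This is a positive algebraic integer fixed by $\lambda\mapsto\lambda^{-1}$,
hence a rational integer. It tends to infinity with $y$, and
\begin{equation}\label{e:size}
\log N\ll LD\ll y^{5/2}\log^4y.
\end{equation}

Write $1/F(z)=\sum_{j\geq0}f_jz^j$. The $f_j$ are integers with
$\max_j|f_j|\leq|\lambda|^{o(L)}$, and
\begin{equation}\label{e:digits}
\frac1N=\sum_{j\geq0}f_j\lambda^{-m_j},\qquad m_j=(D+2j)L.
\end{equation}
For $k,m\geq0$, the formula for $u_k$ shows that
$b_k\lambda^{-m}=O(|\lambda|^{k-m})$ if $k\leq m$, and that
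$b_k\lambda^{-m}=b_{k-m}+O(|\lambda|^{m-k})$ if $k>m$. Hence
$$
\dz{b_k/N}\ll\sum_j|f_j|\,|\lambda|^{-|k-m_j|}\qquad(k\geq0).
$$
Since $D$ is odd, all the $m_j$ are odd multiples of $L$. So if an integer
$k$ lies within $L/2$ of a multiple of $2L$, then
$\dz{b_k/N}\leq|\lambda|^{-L/3}\leq1/(5\sqrt{\log N})$.

Let $S$ be the image in $\Z/t\Z$ of the set of integers whose residue modulo
$2L$ lies in $[0,L/2]$. Then $|S|\geq t/4$, and Lemma~\ref{l:rank} applies
to $S$. Thus $\sigma_1(N)\geq\frac14$, and $\gamma(M)\leq2$ on at least half
of $S$. Proposition~\ref{p:scar}, with $n=(1,0)$ and the matrix $-M$, gives
the required eigenfunction.

Next we bound the order from below. Put $w=\lambda^{2L}$, and let $p\in\CM$
be prime. As $(A^t-I)/N$ is an integer matrix, $N$ divides $\lambda^t-1$ in
the ring of algebraic integers. So $\Phi_p(w)$, which divides $N$, divides
both $w^t-1$ and $w^p-1$. If $p\nmid t$, it therefore divides $w-1$. This is
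impossible, since its norm is at least $w^{p-1}$, while the norm of $w-1$ is
nonzero and has modulus less than $w$. Hence every prime in $\CM$ divides
$t$, and $t\geq e^{cy}$. By \eqref{e:size},
$t\geq\exp((\log N)^{2/5-o(1)})$.

For fixed $y$, distinct sets $\CM$ give distinct integers $N$. Indeed, the
difference of two expansions \eqref{e:digits} is a nontrivial series in
$\lambda^{-L}$ with integer coefficients of size $|\lambda|^{o(L)}$, and its
first nonzero term dominates the rest. Let $\mathcal B$ be the set of all
$N$ obtained in this way, for all large $y$. By \eqref{e:size}, for large
$x$ there is $y=(\log x)^{2/5-o(1)}$ for which all the corresponding $N$ are
at most $x$, and there are at least $e^{cy}$ of them. \qed

\appendix
\section{Background on the factorization norm}

We collect the standard facts about $\gamma$ used above. All matrices are
indexed by $S\times S$ for a finite set $S$.

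\subsection{}
Taking direct sums of representations shows that $\gamma$ is a norm. It is
invariant under transposition and complex conjugation, so it does not
increase on taking real or imaginary parts. Nor does it increase on passing
to a submatrix. Taking tensor products shows that the entrywise product
satisfies
\begin{equation}\label{a:product}
\gamma(M\circ M')\leq\gamma(M)\gamma(M').
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{a:trace}
|M_{kl}|\leq\gamma(M),\qquad\|M\|_1\leq\gamma(M)|S|.
\end{equation}

\subsection{}
Let $M$ be skew. Then
\begin{equation}\label{a:skew}
M_{kl}=\im\ip{\xi_k,\xi_l}\quad\text{for some complex vectors with }
\|\xi_k\|^2\leq\gamma(M).
\end{equation}
To see this, write $M_{kl}=x_k\cdot y_l$ with real vectors of squared norm at
most $\gamma(M)$, and take $\xi_k=(x_k-iy_k)/\sqrt2$.

The normal form of a skew matrix reads
\begin{equation}\label{a:normal}
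M_{kl}=\sum_\nu s_\nu\big(f_\nu(k)g_\nu(l)-g_\nu(k)f_\nu(l)\big),
\qquad s_1\geq s_2\geq\dots\geq0,
\end{equation}
where the real functions $f_\nu,g_\nu$ are orthonormal for the uniform
probability measure on $S$. Here $2\sum s_\nu=\|M\|_1/|S|$ and
$2\sum s_\nu^2=\E_{k,l}M_{kl}^2$. The sum of the first $n$ terms equals
$\im\ip{\xi_k,\xi_l}$, where
$$
\xi_k=\big(\sqrt{s_\nu}\,(g_\nu(k)+if_\nu(k))\big)_{\nu\leq n}\in\C^n,
\qquad\E_k\|\xi_k\|^2\leq\|M\|_1/|S|.
$$
In particular, by Markov's inequality, $\gamma(M)\leq2\|M\|_1/|S|$ after
restriction to a subset containing at least half of $S$.

\end{document}
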